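\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathcal C}
\newcommand{\LL}{\mathcal L}
\newcommand{\thit}{t_{\rm hit}}
\newcommand{\tcov}{t_{\rm cov}}
\newcommand{\Var}{\operatorname{Var}}

\title[Cover times and the free field]{Cover times and the Gaussian free field beyond the leading order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\CC$ be the cover time of a finite connected graph with $m$ edges, and let $M$ be the maximum of its zero-average Gaussian free field. We prove an exact identity linking the laws of $\CC$ and $M$. It implies that on every graph the two can be coupled so that, up to errors of smaller order,
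$$0\le \CC-mM^2\le \tfrac12\,\thit\log(\tcov/\thit).$$
Here $\thit$ and $\tcov$ are the largest expected hitting and cover times. Both ends of this window are attained. In particular, the log-log discrepancy between cover times and free fields in two dimensions is the largest possible on any graph.
\end{abstract}
\maketitle

\section{Introduction}
Let $V$ be the vertex set of a finite connected graph with $n\ge2$ vertices, whose edges carry conductances $c_{xy}=c_{yx}>0$. We call this a network. Put $c_x=\sum_yc_{xy}$, $m=\frac12\sum_xc_x$ and $\pi(x)=c_x/2m$. With unit conductances, $m$ is the number of edges. Let $X$ be the random walk that jumps from $x$ to $y$ at rate $c_{xy}/c_x$, let $H_y$ be its hitting time of $y$, and let $\CC=\max_yH_y$ be its cover time. Set
\begin{equation}\label{def}
\tcov=\max_x\E_x\CC,\qquad \thit=\max_{x,y}\E_xH_y,\qquad \Lambda=\tcov/\thit .
\end{equation}
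By Matthews' bound \cite{Mat}, $1\le\Lambda\le1+\log n$.

Let $\eta$ be the Gaussian free field (GFF) with zero average. This is the centered Gaussian field for which $\E(\eta_x-\eta_y)^2$ is the effective resistance $R(x,y)$ and $\sum_x\pi(x)\eta_x=0$. Write $M=\max_x\eta_x$. Ding, Lee and Peres \cite{DLP} proved that $\tcov\asymp m(\E M)^2$. Their work, continued by Ding \cite{Ding} and completed by Zhai \cite{Zhai}, gives
\begin{equation}\label{zhai}
\tcov=m(\E M)^2+O\big(\thit\sqrt\Lambda\big),
\end{equation}
together with concentration of $\CC$ on the scale of the error term.

In two dimensions much more is known, and the finer terms of the two sides disagree. On the torus $\mathbb Z_N^2$, with errors bounded in probability,
\begin{align}
\sqrt{\CC/m}&=\sqrt{2/\pi}\,\big(\log N-\tfrac14\log\log N\big)+O(1),\label{torusC}\\
M&=\sqrt{2/\pi}\,\big(\log N-\tfrac38\log\log N\big)+O(1).\label{torusM}
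\end{align}
The coefficient $\frac14$ was found in \cite{BK,Abe}. Bounded errors were first obtained by Belius, Rosen and Zeitouni \cite{BRZ}, for Brownian motion on the sphere; for the torus see \cite{DRZ26,Zhou}. For \eqref{torusM} see \cite{BZ} and \cite[Theorem 1.2]{DiRZ}. Thus $\CC$ fluctuates on the scale $\thit$, and it exceeds $mM^2$ by an amount of order $\thit\log\Lambda$. Neither effect is visible in \eqref{zhai}.

\subsection{The cover time on the scale of the hitting time}
We determine how far apart $\CC$ and $mM^2$ can be, as random variables, on an arbitrary network. Let
\begin{equation}\label{gamma}
\gamma=\max_{x,y}\,(\E_xH_y-\E_\pi H_y)/\thit\in(0,1].
\end{equation}
The quantity $\gamma\thit$ is one of the standard versions of the mixing time \cite[Chapter 4]{AF}. Throughout, $K$ denotes a universal constant, not always the same one.

\begin{theorem}\label{thm-main}
On every network, $M$ and the cover time of the walk started from $\pi$ can be coupled so that
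\begin{align}
\E\big(mM^2-\CC\big)_+&\le\tfrac12\thit,\label{main-low}\\
\E\big(\CC-mM^2-\tfrac12\thit\log\Lambda\big)_+&\le K\thit\big(1+\gamma^{1/4}\sqrt{\log\Lambda}\big),\label{main-up}\\
\E\big|\CC-mM^2\big|&\le\tfrac12\thit\log\Lambda+6\thit.\label{main-L1}
\end{align}
\end{theorem}

By \eqref{main-L1}, the GFF governs the fluctuations of the cover time as well as its size. Along any sequence of networks, and for any scale $\alpha\gg\thit(1+\log\Lambda)$ and any centering $\beta$, the variables $(\CC-\beta)/\alpha$ and $(mM^2-\beta)/\alpha$ have the same limit laws. Note that $\log\Lambda\le1+\log\log n$ for $n\ge3$.

The window cannot be narrowed. On the complete graph, $\thit=n-1$, and
$$\CC/\thit=\log n+O(1),\qquad mM^2/\thit=\log n-\tfrac12\log\log n+O(1).$$
So $\CC-mM^2$ lies at the upper end. By \eqref{torusC} and \eqref{torusM}, the same is true on $\mathbb Z_N^2$. For the lower end, take a star with $n$ unit edges and one further edge of conductance $(\log n)^{-1/2}$. Then $\thit\asymp n\sqrt{\log n}$ and $\Lambda\to\infty$, while $\CC-mM^2=O(n\log\log n)=o(\thit)$ in probability.

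For the mean there is an exact formula. Let $t_{\min}=\min_{x\ne y}\E_xH_y$.

\begin{theorem}\label{thm-mean}
Start the walk from $\pi$, independently of $\eta$. List the vertices as $x_1,\dots,x_n$ in order of first visit, and set $M_k=\max_{j\ge k}\eta_{x_j}$ and $M_{n+1}=0$. Then
\begin{equation}\label{exact}
\E_\pi\CC=m\,\E M^2+m\,\E\sum_{k=1}^n(M_k-M_{k+1})^2 .
\end{equation}
Moreover,
\begin{equation}\label{mean}
\big(\tfrac12t_{\min}\log\Lambda-K\thit\big)_+\le\tcov-m(\E M)^2\le\tfrac12\thit\log\Lambda+7\thit .
\end{equation}
\end{theorem}

In words, the discrepancy is the quadratic variation of the maximum of the field over the unvisited set. The bounds \eqref{mean} contain \eqref{zhai}. They also contain the relation $\tcov\asymp m(\E M)^2$, because $\thit\le2m\max R\le4\pi m(\E M)^2$.

When time is measured at one vertex, the comparison holds at every probability level and with no error term. Let $L^x_t=c_x^{-1}\int_0^t\mathbf 1_{X_s=x}\,ds$. With $Z$ a standard normal variable, set
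\begin{equation}\label{hsigma}
h_\sigma(u)=-\sigma^2\log\P(\sigma Z>u).
\end{equation}
For $u\ge0$ this equals $\frac12u^2+\sigma^2\log(1+u/\sigma)+O(\sigma^2)$.

\begin{theorem}\label{thm-root}
Let $o\in V$, let $\emptyset\ne B\subseteq V\setminus\{o\}$, and let $\sigma^2=\max_{x\in B}R(o,x)$. Start the walk at $o$, and let $T$ be its local time at $o$ when $B$ has been covered. Then for all $u\ge0$,
\begin{equation}\label{root}
\P\big(T>h_\sigma(u)\big)\le\P\Big(\max_{x\in B}(\eta_x-\eta_o)>u\Big)\le\P\big(T>\tfrac12u^2\big).
\end{equation}
\end{theorem}

The second inequality follows from Zhai's stochastic domination \cite{Zhai}. The first is the new one. It is an equality for a star with center $o$ and equal conductances.

We give two applications. The first decides, for transitive graphs, when the cover time is more concentrated than the general bound $\sqrt{\tcov\thit}$ of \cite{Zhai}.

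\begin{corollary}\label{cor-trans}
Consider a vertex-transitive network, and let $\lambda_1\le\dots\le\lambda_{n-1}$ be the nonzero eigenvalues of minus the generator of $X$. Then
\begin{equation}\label{trans}
\E|\CC-\E\CC|\le K\Big(\tcov\sum_{i}\frac1{\lambda_i\log(i+1)}\Big)^{1/2}+K\thit(1+\log\Lambda).
\end{equation}
Along a sequence of such networks with $\Lambda\to\infty$, one has $\E|\CC-\E\CC|=o(\sqrt{\tcov\thit})$ if and only if $\lambda_1\thit\to\infty$.
\end{corollary}

The second shows that the centering of \cite{BRZ} bounds the mean cover time on every surface.

\begin{corollary}\label{cor-surf}
Let $\CC_\epsilon$ be the $\epsilon$-cover time of Brownian motion on a closed connected Riemannian surface $S$ of area $|S|$. As $\epsilon\to0$,
$$\sqrt{\E\,\CC_\epsilon}\le\sqrt{2|S|/\pi}\,\big(\log\epsilon^{-1}-\tfrac14\log\log\epsilon^{-1}\big)+O(1).$$
\end{corollary}

\subsection{Methods and limitations}\label{sec-methods}
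The three theorems come from one identity, which allows any clock. Let $\nu$ be a probability measure on $V$. Subtract a constant from the GFF so that $\sum_x\nu(x)\eta_x=0$, start the walk from $\nu$ independently of $\eta$, and put
\begin{equation}\label{clock}
A_t=\sum_x\nu(x)L^x_t,\qquad Y=\frac12\sum_x\nu(x)\eta_x^2 .
\end{equation}
Let $B\subseteq V$ be nonempty. From now on $n=|B|$, and $B=V$ unless stated otherwise. List $B$ as $x_1,\dots,x_n$ in order of first visit, and define
\begin{equation}\label{TM}
T_k=A_{H_{x_k}},\qquad T=T_n,\qquad M_k=\max_{j\ge k}\eta_{x_j},\qquad M=M_1 .
\end{equation}

\begin{theorem}\label{thm-id}
Let $b\in\R$ and set $M_{n+1}=b$. Let $f:\R^2\to\R$ be such that $f,\partial_1f,\partial_2f,\partial_1^2f$ are continuous and of at most polynomial growth. Then
\begin{equation}\label{id}
\E f(T+Y,b)-\E f(Y,M)=\E\sum_{k=1}^n\int_{M_{k+1}}^{M_k}\big(M_k\,\partial_1f-\partial_2f\big)(T_k+Y,v)\,dv .
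\end{equation}
The integral with $k=n$ is an oriented one.
\end{theorem}

To read \eqref{id}, note that for $k<n$ and $M_{k+1}\le v<M_k$, the level set $\{x\in B:\eta_x>v\}$ is covered at clock time $T_k$, and its last point is $x_k$. The identity says that as $v$ decreases, the cover time of the level set grows at a mean speed equal to the value of the field at that last point. This value is $v$ plus an overshoot. Integrating $v$ gives $M^2/2$. The overshoot is nonnegative, and its mean is at most about $\sigma^2/v$, where $\sigma^2$ is the hitting time on the clock $A$. Integrating it gives the logarithm.

We use no barriers, majorizing measures or metric graphs. The choice $\nu=\pi$ treats real time directly. This avoids the passage through inverse local time, which \cite[Section 1.1]{DRZ26} singles out as the obstacle to sharp results by isomorphism methods.

The method does not in general locate $\CC$ inside the window. In the plane it gives the upper half of \eqref{torusC} in a few lines (Section \ref{sec-plane}), but not the lower half. It also does not give limit laws on the scale $\thit$.

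\subsection{Background}
The leading order in two dimensions is due to \cite{DPRZ}. The mismatch with the GFF was first proved for the binary tree \cite{DZ12}. Limit laws are now known for that tree \cite{CLS,DRZ21}, for wired planar domains \cite{LS26}, and for the torus \cite{DRZ26,Zhou}. These proofs depend on the geometry of the space at hand. For general graphs, \eqref{zhai} was, to our knowledge, the best available comparison.

Several ideas used here come from earlier work. Theorem \ref{thm-id} is a relative of the generalized second Ray--Knight theorem \cite{EKMRS}. Proofs of such theorems by martingales and by Gaussian integration by parts appear in \cite{ST,BHS}; we apply these tools to the maximum of the field over the unvisited set. Thinning the late points by an independent field is the source of the log-log shift in \cite{CLS,LS24}. The zero-average field enters the study of real time in \cite{ABL,LS26,Zhou}. The variance bound behind Corollary \ref{cor-trans} is the hypercontractive method of Talagrand and Chatterjee \cite{Ch}, and a spectral criterion for first-order concentration is given in \cite{Her}. The proof of Corollary \ref{cor-surf} is Matthews' argument \cite{Mat}, with the uniform random order replaced by a Gaussian one.

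\subsection{Open problems}
For transitive graphs with $\Lambda\to\infty$, is $\CC-mM^2$ deterministic up to $O(t_{\rm hit})$ in some coupling? A positive answer would reduce tightness on all such graphs to a Gaussian question. We also do not know whether the term $\gamma^{1/4}\sqrt{\log\Lambda}$ in \eqref{main-up} is needed.

\subsection{Structure of the paper}
Section \ref{sec-not} fixes the normalization. Sections \ref{sec-up} and \ref{sec-low} prove the upper and lower bounds in Theorems \ref{thm-main}--\ref{thm-root}. They assume Theorem \ref{thm-id} and the Gaussian estimates of Proposition \ref{prop-gap}, which are proved in Sections \ref{sec-id} and \ref{sec-gap} respectively. Section \ref{sec-cor} contains the applications.

\subsection{Index of notation}
\begin{center}
\begin{tabular}{ll@{\qquad}ll}
$\tcov,\thit,\Lambda$&\eqref{def}&$T_k,T,M_k,M$&\eqref{TM}\\
$\gamma$&\eqref{gamma}&$\LL$&\eqref{lap}\\
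$h_\sigma$&\eqref{hsigma}&$G,q_t$&\eqref{green}\\
$A_t,Y$&\eqref{clock}&$D_k,a,J$&\eqref{gaps}
\end{tabular}
\end{center}

\section{Clocks and notation}\label{sec-not}
For $\phi\in\R^V$ write
\begin{equation}\label{lap}
\LL\phi(x)=\sum_yc_{xy}(\phi_y-\phi_x).
\end{equation}
The field of Section \ref{sec-methods} has density proportional to $\exp(\frac12\sum_x\phi_x\LL\phi(x))$ on the hyperplane $\sum_x\nu(x)\phi_x=0$. We denote its covariance by $G$. Two choices of $\nu$ will be used.

If $\nu=\delta_o$, then $\eta_o=0$, $Y=0$ and $A_t=L^o_t$. Here $G$ is the Green function of the walk killed at $o$, so $G\ge0$ and $G(x,x)=R(o,x)$.

If $\nu=\pi$, then $A_t=t/2m$. With $q_t(x,y)=\P_x(X_t=y)/\pi(y)-1$, the usual formulas for the fundamental matrix \cite[Chapter 2]{AF} give
\begin{equation}\label{green}
2m\,G(x,y)=\int_0^\infty q_t(x,y)\,dt=\E_\pi H_y-\E_xH_y .
\end{equation}
Multiplying all conductances by a constant changes neither the walk nor the law of $mM^2$. Whenever $\nu=\pi$, we may therefore assume that $2m=\thit$. Then $T=\CC/\thit$ and $\frac12M^2=mM^2/\thit$. By \eqref{green} and the symmetry of $G$, for $x\ne y$,
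\begin{equation}\label{norm}
0<G(x,x)\le1,\qquad \frac{t_{\min}}{\thit}\le G(x,x)-G(x,y)\le1,\qquad G(x,y)\ge-\gamma .
\end{equation}
In this case $M\ge0$ and $\E Y\le\frac12$, and $\Var M\le1$ by the Gaussian Poincar\'e inequality.

The coupling in Theorem \ref{thm-main} is the monotone one, in which $T$ and $M$ are nondecreasing functions of one uniform variable. If integrable variables $U,U'$ are coupled in this way, then
\begin{equation}\label{dual}
\E(U-U')_+=\int\big(\P(U>t)-\P(U'>t)\big)_+dt=\sup_g\big(\E g(U)-\E g(U')\big).
\end{equation}
The supremum runs over nondecreasing $1$-Lipschitz functions $g$. We call such a function \emph{smooth} if it is $C^2$ with $g''$ bounded.

Finally, set
\begin{equation}\label{gaps}
D_k=M_k-M_{k+1}\quad(k<n),\qquad a(v)=\frac1{v\vee1},\qquad J=\int_{M_n}^{M_1}a(v)\,dv .
\end{equation}
Sums $\sum_k$ without limits run over $1\le k<n$. Since $a$ is nonincreasing,
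\begin{equation}\label{Jbound}
\sum_kD_k\,a(M_k)\le J\le\log(M_1\vee1)+(1-M_n)_+ .
\end{equation}

\section{The upper bound}\label{sec-up}
Given the walk, the order $x_1,\dots,x_n$ is deterministic. We can thus use the following proposition, whose proof is deferred to Section \ref{sec-gap}.

\begin{proposition}\label{prop-gap}
Let $(\xi_1,\dots,\xi_n)$ be a centered Gaussian vector with almost surely distinct coordinates. Suppose that for some $r,\gamma\in[0,1]$ its covariance satisfies
$$0<G_{kk}\le1,\qquad r\le G_{kk}-G_{kj}\le1,\qquad G_{kj}\ge-\gamma\qquad(j\ne k).$$
Let $M_k=\max_{j\ge k}\xi_j$, and define $D_k$ by \eqref{gaps}. Then
\begin{align}
\E\sum_kD_k^2&\le\log(1+\E M_1^2)+7,\label{gap2}\\
\E\sum_kD_k^3/a(M_k)&\le3\log(1+\E M_1^2)+31,\label{gap3}\\
\E\sum_kD_k^2&\ge2r\,\E\log(M_1\vee1)-K.\label{gaplow}
\end{align}
If $w_k:\R\to[0,1]$ are $C^1$ functions with $|w_k'(v)|\le\kappa(1+|v|)$, then
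\begin{equation}\label{gapw}
\E\sum_k\int_{M_{k+1}}^{M_k}\big(M_k-v-a(v)\big)w_k(v)\,dv\le2+\gamma\kappa\,\E\sum_k(D_k^2+D_k^3).
\end{equation}
\end{proposition}

\subsection{The mean}
\begin{proof}[Proof of \eqref{exact} and of the upper bound in \eqref{mean}]
Apply Theorem \ref{thm-id} with $\nu=\pi$, $b=0$ and $f(t,v)=t+v^2/2$. This gives
$$\E T-\tfrac12\E M^2=\tfrac12\E\sum_kD_k^2+\tfrac12\E M_n^2,$$
which is \eqref{exact}. In particular,
\begin{equation}\label{M2}
\E M^2\le2\,\E T\le2\Lambda .
\end{equation}
We have $\E M_n^2=\E G(x_n,x_n)\le1$. Hence \eqref{norm} and \eqref{gap2} yield
\begin{equation}\label{meanT}
\E T-\tfrac12\E M^2\le\tfrac12\log(1+2\Lambda)+4\le\tfrac12\log\Lambda+5 .
\end{equation}
From any start, the walk can first reach an independent $\pi$-distributed vertex and then cover $V$. So $\Lambda\le\E T+1$. Together with $\E M^2\le(\E M)^2+1$, this proves the upper bound in \eqref{mean}.
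\end{proof}

\subsection{Real time}
\begin{proof}[Proof of \eqref{main-up}]
Let $\ell=1+\log\Lambda$ and $h(v)=\frac12v^2+\int_0^va$. Let $g$ be smooth, with $\kappa=\sup|g''|$. Apply Theorem \ref{thm-id} with $\nu=\pi$, $b=0$ and $f(t,v)=g(t+h(v))$. The term $k=n$ is at most $\E(\frac12M_n^2+|M_n|)\le\frac32$. Removing $Y$ from the left side of \eqref{id} costs at most $\E Y\le\frac12$. Therefore
\begin{equation}\label{start}
\E g(T)-\E g(h(M))\le2+\E\sum_k\int_{M_{k+1}}^{M_k}\big(M_k-v-a(v)\big)\,g'\big(T_k+Y+h(v)\big)\,dv .
\end{equation}

We first replace $Y$ by $\E Y$ on the right side. The error is at most
\begin{equation}\label{err}
\kappa\sqrt\gamma\;\E\Big[\Xi\Big(\tfrac12\sum_kD_k^2+J\Big)\Big],\qquad\text{where }\Xi=|Y-\E Y|/\sqrt\gamma .
\end{equation}
Write $Y=\frac12\sum_i\mu_iZ_i^2$, where the $Z_i$ are independent standard normal variables and the $\mu_i\ge0$ are the eigenvalues of the matrix $G(x,y)\pi(y)$. The trace of this matrix is at most $1$. Its rows sum to zero and $G\ge-\gamma$, so each row has $\ell^1$ norm at most $2\gamma$. Hence $\mu_i\le2\gamma$ and $\sum_i\mu_i^2\le2\gamma$. It follows that $\E\,\Xi^4\le K$.

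Next, note that
\begin{equation}\label{logM}
\log(M\vee1)\le\tfrac12\log\Lambda+M/\sqrt\Lambda .
\end{equation}
With \eqref{Jbound} and \eqref{M2}, this gives $\E J^2\le K\ell^2$. By the inequality of the arithmetic and geometric means and \eqref{Jbound},
$$2\,\Xi\sum_kD_k^2\le\Xi^2J+\sum_kD_k^3/a(M_k).$$
The Cauchy--Schwarz inequality and \eqref{gap3} now show that \eqref{err} is at most $K\kappa\sqrt\gamma\,\ell$.

After the replacement, condition on the walk and use \eqref{gapw} with $w_k(v)=g'(T_k+\E Y+h(v))$. This is allowed since $|h'(v)|\le1+|v|$. By \eqref{gap2} and \eqref{gap3}, the sum is at most $2+K\kappa\gamma\ell$. We have shown that
\begin{equation}\label{smooth}
\E g(T)-\E g(h(M))\le4+K\kappa\sqrt\gamma\,\ell .
\end{equation}

By convolution, any nondecreasing $1$-Lipschitz function is within $\delta$, uniformly, of a smooth one with $\kappa\le K/\delta$. Take $\delta=\gamma^{1/4}\ell^{1/2}$. Also, \eqref{logM} gives $h(M)\le\frac12M^2+\frac12\log\Lambda+1+M/\sqrt\Lambda$. So for every nondecreasing $1$-Lipschitz $g$,
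$$\E g(T)-\E g\big(\tfrac12M^2+\tfrac12\log\Lambda\big)\le K\big(1+\gamma^{1/4}\ell^{1/2}\big).$$
By \eqref{dual}, this is \eqref{main-up}.
\end{proof}

\subsection{Local time}
\begin{proof}[Proof of the first inequality in \eqref{root}]
Take $\nu=\delta_o$. The function $h_\sigma$ is positive and increasing, and $h_\sigma'(v)=\E[\sigma Z\mid\sigma Z>v]$. We claim that for $x\in B$, $U\subseteq B\setminus\{x\}$ and $v\in\R$,
\begin{equation}\label{overshoot}
\E\big[\eta_x-h_\sigma'(v);\ \eta_x>v,\ \eta_y\le v\text{ for all }y\in U\big]\le0 .
\end{equation}

First, $h_\sigma'(v)$ is nondecreasing in $\sigma$. For $v\ge0$, this holds because the ratio of the wider Gaussian density to the narrower one increases on $(v,\infty)$. For $v<0$, the numerator $\E[\sigma Z;\sigma Z>v]=\sigma e^{-v^2/2\sigma^2}/\sqrt{2\pi}$ increases with $\sigma$, while $\P(\sigma Z>v)$ decreases. Since $G(x,x)\le\sigma^2$, we get $\E[\eta_x\mid\eta_x>v]\le h_\sigma'(v)$.

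Second, $\eta$ is the sum of $\eta_xG(x,\cdot)/G(x,x)$ and a field independent of $\eta_x$. As $G\ge0$, the conditional probability given $\eta_x$ that $\eta\le v$ on $U$ is nonincreasing in $\eta_x$. Under $\P(\cdot\mid\eta_x>v)$ it therefore has nonpositive covariance with $\eta_x$. This proves \eqref{overshoot}.

Now apply Theorem \ref{thm-id} with $b<0$ and $f(t,v)=g(t+h_\sigma(v))$, for $g$ smooth. Given the walk, a term with $k<n$ has expectation
$$\int_\R g'\big(T_k+h_\sigma(v)\big)\,\E\big[\eta_{x_k}-h_\sigma'(v);\ M_{k+1}\le v<\eta_{x_k}\,\big|\,X\big]\,dv,$$
which is nonpositive by \eqref{overshoot}. For $k=n$, split the oriented integral as
$$\int_b^{M_n}=\int_b^\infty\mathbf 1_{v<M_n}-\int_{-\infty}^b\mathbf 1_{M_n\le v}.$$
The first part has nonpositive expectation, by \eqref{overshoot} with $U=\emptyset$. The second contributes at most $\E[(|M_n|+h_\sigma'(0))(b-M_n)_+]$, which tends to $0$ as $b\to-\infty$. Hence $\E g(T)\le\E g(h_\sigma(M))$ for all smooth $g$. Thus $h_\sigma(M)$ stochastically dominates $T$, as required.
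\end{proof}

\section{The lower bound}\label{sec-low}
\begin{proposition}\label{prop-dom}
For any $\nu$ and $B$, the variable $T+Y$ stochastically dominates $\frac12M^2+Y$.
\end{proposition}
\begin{proof}
Apply Theorem \ref{thm-id} with $b=0$ and $f(t,v)=g(t+v^2/2)$, for $g$ smooth. The $k$-th term is $\int_{M_{k+1}}^{M_k}(M_k-v)\,g'(T_k+Y+v^2/2)\,dv$. It is nonnegative whichever way the integral is oriented.
\end{proof}

\begin{proof}[End of the proofs of Theorems \ref{thm-main}--\ref{thm-root}]
For $\nu=\delta_o$ we have $Y=0$, and the proposition gives the second inequality in \eqref{root}.

Let $\nu=\pi$. For nondecreasing $1$-Lipschitz $g$,
$$\E g(\tfrac12M^2)\le\E g(\tfrac12M^2+Y)\le\E g(T+Y)\le\E g(T)+\tfrac12 .$$
By \eqref{dual}, this proves \eqref{main-low}. Then \eqref{main-L1} follows from \eqref{meanT} and
$$\E|T-\tfrac12M^2|=\E(T-\tfrac12M^2)+2\,\E(\tfrac12M^2-T)_+ .$$

It remains to prove the lower bound in \eqref{mean}. By \eqref{exact}, $\Lambda-\frac12(\E M)^2\ge\frac12\E\sum_kD_k^2\ge0$. We apply \eqref{gaplow} with $r=t_{\min}/\thit$. The function $\log(v\vee1)$ is $1$-Lipschitz and $\Var M\le1$. The upper bound in \eqref{mean} gives $(\E M)^2\ge\Lambda-14$. Therefore
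$$\E\log(M\vee1)\ge\log(\E M\vee1)-1\ge\tfrac12\log\Lambda-K,$$
and the claim follows.
\end{proof}

\section{Gap estimates}\label{sec-gap}
We prove Proposition \ref{prop-gap}. The only tool is Gaussian integration by parts, $\E[\xi_kF(\xi)]=\sum_jG_{kj}\E[\partial_jF(\xi)]$. Every function $F$ below is locally Lipschitz, has a gradient of polynomial growth, and is almost surely differentiable at $\xi$. So the formula applies.

Fix $k<n$, and let $j^*>k$ be the index with $\xi_{j^*}=M_{k+1}$. We have $D_k=(\xi_k-M_{k+1})_+$, and $\xi_k=M_k$ on $\{D_k>0\}$. Put $\zeta=(1-M_n)_+$. Since $M_n=\xi_n$ has variance at most $1$,
\begin{equation}\label{zeta}
\sum_kD_k\mathbf 1_{M_k\le1}\le\zeta,\qquad\E\zeta^2\le2,\qquad\E\zeta^4\le10 .
\end{equation}
Let $\varphi(v)=\min(v_+,a(v))$. It equals $0$ for $v\le0$, $v$ on $[0,1]$, and $1/v$ for $v\ge1$.

\begin{proof}[Proof of \eqref{gapw}]
Write $w=w_k$, and let integrals without limits run over $[M_{k+1},M_k]$. Set
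$$I=\int(M_k-v)w(v)\,dv=\int_{M_{k+1}}^\infty(\xi_k-v)_+w(v)\,dv .$$
Then $0\le I\le D_k^2/2$. Its nonzero partial derivatives are $\partial_kI=\int w$ and $\partial_{j^*}I=-D_kw(M_{k+1})$. Integration by parts with $F=\varphi(\xi_k)I$ gives
$$\E\Big[\big(M_k\varphi(M_k)-G_{kk}\varphi'(M_k)\big)I\Big]=\E\Big[\varphi(M_k)\Big(G_{kk}\int w-G_{kj^*}D_kw(M_{k+1})\Big)\Big].$$
The factor $v\varphi(v)-G_{kk}\varphi'(v)$ is at least $1$ for $v>1$, and at least $-1$ for $v<1$. So the left side is at least $\E I-\E[D_k^2;M_k\le1]$.

For the right side, let $\gamma_k=\max_j(-G_{kj})_+$. Then $\gamma_k\le\gamma$ and $G_{kk}+\gamma_k\le1$. We bound $-G_{kj^*}$ by $\gamma_k$ and use
$$D_kw(M_{k+1})=\int w-\int(M_k-v)w'(v)\,dv .$$
This shows that the right side is at most
$$\E\Big[\varphi(M_k)\int w\Big]+\gamma\kappa\,\E\Big[\varphi(M_k)\int(M_k-v)(1+|v|)\,dv\Big].$$
For $v\in[M_{k+1},M_k]$ we have $\varphi(M_k)\le a(v)$ and $\varphi(M_k)(1+|v|)\le2+D_k$. Hence
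$$\E I-\E\int a(v)w(v)\,dv\le\E[D_k^2;M_k\le1]+\gamma\kappa\,\E(D_k^2+D_k^3).$$
Sum over $k$ and use \eqref{zeta}.
\end{proof}

\begin{proof}[Proof of \eqref{gap2} and \eqref{gap3}]
Take $w_k\equiv1$ and $\kappa=0$ in \eqref{gapw}. By \eqref{Jbound} and Jensen's inequality,
$$\E\sum_kD_k^2\le2\,\E J+4\le\log(1+\E M_1^2)+2\sqrt2+4,$$
which gives \eqref{gap2}. Integration by parts with $F=D_k^3$ gives
$$\E[M_kD_k^3]=3\,\E[D_k^2(G_{kk}-G_{kj^*})]\le3\,\E D_k^2 .$$
Now $1/a(M_k)=M_k+(1-M_k)_+$, and $\sum_kD_k^3(1-M_k)_+\le\zeta^4$. So \eqref{gap3} follows from \eqref{gap2} and \eqref{zeta}.
\end{proof}

\begin{proof}[Proof of \eqref{gaplow}]
For $\psi\in\{\varphi,\varphi^2\}$, integration by parts with $F=\psi(\xi_k)D_k^2$ gives
\begin{equation}\label{psi}
\E\Big[\big(M_k\psi(M_k)-G_{kk}\psi'(M_k)\big)D_k^2\Big]=2\,\E\big[\psi(M_k)D_k(G_{kk}-G_{kj^*})\big].
\end{equation}
For $\psi=\varphi^2$, the factor in front of $D_k^2$ is at least $a(M_k)-3\cdot\mathbf 1_{M_k\le1}$. Also $\sum_kD_ka(M_k)^2\le\int_{M_n}^\infty a^2\le1+\zeta$. Therefore
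\begin{equation}\label{small}
\E\sum_kD_k^2\,a(M_k)\le3\,\E\zeta^2+2\,\E(1+\zeta)\le11 .
\end{equation}
For $\psi=\varphi$, the factor is at most $1+a(M_k)$. So \eqref{psi} and \eqref{small} give
$$\E\sum_kD_k^2+11\ge2r\,\E\sum_k\varphi(M_k)D_k .$$
If $M_k>1$, then
$$\varphi(M_k)D_k\ge\int_{M_{k+1}\vee1}^{M_k}\Big(\frac1v-\frac{M_k-v}{vM_k}\Big)dv\ge\log\frac{M_k}{M_{k+1}\vee1}-D_k^2\,a(M_k).$$
The logarithms sum to $\log(M_1\vee1)-\log(M_n\vee1)$. Since $\E\log(M_n\vee1)\le1$, a second use of \eqref{small} finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm-id}: the identity}\label{sec-id}
For $U\subseteq B$ let $M_U=\max_{y\in U}\eta_y$, with $M_\emptyset=b$. Define
$$F(t,v)=\int_b^v\partial_1f(t,u)\,du,\qquad W(x,U,t)=\E\big[f(t+Y,M_U)-\eta_xF(t+Y,M_U)\big].$$
The expectation is over $\eta$ only. The function $W$ is $C^1$ in $t$ and has polynomial growth.

\begin{lemma}\label{lem-harm}
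If $U\ne\emptyset$ and $x\notin U$, then $\LL W(\cdot,U,t)(x)+\nu(x)\,\partial_tW(x,U,t)=0$.
\end{lemma}
\begin{proof}
The vector $e=\mathbf 1_{\{x\}}-\nu(x)\mathbf 1$ lies in the hyperplane that carries $\eta$. At a point $\phi$ of this hyperplane, we compute three derivatives in the direction $e$.
\begin{itemize}
\item The logarithm of the density has derivative $\LL\phi(x)$, since $\sum_z\LL\phi(z)=0$.
\item $Y$ has derivative $\nu(x)\phi_x$, since $\sum_z\nu(z)\phi_z=0$.
\item $M_U$ has derivative $-\nu(x)$, since $e$ takes this constant value on $U$.
\end{itemize}
Integrate by parts along $e$ and use $\partial_2F=\partial_1f$. With all functions evaluated at $(t+Y,M_U)$, we get
$$\E\big[\LL\eta(x)\,F\big]=\nu(x)\,\E\big[\partial_1f-\eta_x\partial_1F\big].$$
The left side is $-\LL W(\cdot,U,t)(x)$, and the right side is $\nu(x)\partial_tW(x,U,t)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-id}]
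The Markov process $(X_s,A_s)$ has generator $c_x^{-1}(\LL+\nu(x)\partial_t)$. By Lemma \ref{lem-harm}, for fixed $U\neq\emptyset$ the process $W(X_s,U,A_s)$, stopped when $X$ enters $U$, is a martingale. Entrance times have exponential tails, so optional stopping applies.

Let $U_k=\{x_k,\dots,x_n\}$ and $U_{n+1}=\emptyset$. For $k<n$, the set $U_{k+1}$ is known at time $H_{x_k}$, and the walk enters it at $x_{k+1}$. By the strong Markov property,
$$\E W(X_0,B,0)=\E W(x_1,U_1,T_1),\qquad\E W(x_k,U_{k+1},T_k)=\E W(x_{k+1},U_{k+1},T_{k+1}).$$
Summing these relations gives
$$\E W(x_n,\emptyset,T)-\E W(X_0,B,0)=\sum_{k=1}^n\E\big[W(x_k,U_{k+1},T_k)-W(x_k,U_k,T_k)\big].$$
The first term on the left is $\E f(T+Y,b)$, because $F(\cdot,b)=0$. The second is $\E f(Y,M)$, because $X_0$ has law $\nu$ and $\sum_x\nu(x)\eta_x=0$. The $k$-th term on the right is
$$\E\int_{M_{k+1}}^{M_k}\big(\eta_{x_k}\partial_1f-\partial_2f\big)(T_k+Y,v)\,dv .$$
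Finally, $\eta_{x_k}=M_k$ whenever $M_k\ne M_{k+1}$.
\end{proof}

\section{Proofs of the corollaries}\label{sec-cor}
\subsection{Transitive networks}
\begin{proof}[Proof of Corollary \ref{cor-trans}]
Take $\nu=\pi$ and $2m=\thit$. Let $x^*(\eta)$ be the maximizer of $\eta$. By transitivity it has law $\pi$. Let $\eta^\rho=\rho\eta+\sqrt{1-\rho^2}\,\eta'$, where $\eta'$ is an independent copy of $\eta$. We use the Gaussian covariance formula and hypercontractivity, see \cite{Ch}:
$$\Var M=\int_0^1\E\,G\big(x^*(\eta),x^*(\eta^\rho)\big)\,d\rho,\qquad\E[\psi(\eta)\psi(\eta^\rho)]\le\|\psi(\eta)\|_{1+\rho}^2 .$$
By \eqref{green} and reversibility,
$$2m\,G(x,y)=\int_0^\infty\sum_z\pi(z)\,q_{t/2}(x,z)\,q_{t/2}(y,z)\,dt .$$
The function $\psi=q_{t/2}(x^*(\cdot),z)$ has $\|\psi\|_1\le2$ and $\|\psi\|_2^2=q_t(z,z)=\theta(t)$, where $\theta(t)=\sum_ie^{-\lambda_it}$. By H\"older's inequality,
$$\|\psi\|_{1+\rho}^2\le\theta(t)\min\big(1,4/\theta(t)\big)^{(1-\rho)/2}.$$
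Integrate over $\rho$ and $t$, and use $\theta(t)\ge ie^{-\lambda_it}$. This gives
$$m\Var M\le K\int_0^\infty\frac{\theta(t)\,dt}{\log(2+\theta(t))}\le K\sum_i\frac1{\lambda_i}\int_0^1\frac{dy}{\log(2+iy)}\le K\sum_i\frac1{\lambda_i\log(i+1)} .$$
By the Cauchy--Schwarz inequality and \eqref{M2},
$$m\,\E|M^2-(\E M)^2|\le2(\tcov\,m\Var M)^{1/2}.$$
Together with \eqref{main-L1}, this proves \eqref{trans}.

Now let $\Lambda\to\infty$. We have $\sum_i1/\lambda_i=\E_\pi H_x\le\thit$. So for each $j\ge2$, the sum in \eqref{trans} is at most $2j/\lambda_1+\thit/\log j$. If $\lambda_1\thit\to\infty$, the sum is therefore $o(\thit)$, and $\E|\CC-\E\CC|=o(\sqrt{\tcov\thit})$.

Conversely, suppose that $\E|T-\E T|=o(\sqrt\Lambda)$. Here $\E T=\Lambda$ by transitivity, so \eqref{main-L1} shows that $M-\sqrt{2\Lambda}\to0$ in probability. Assume that $1/(\lambda_1\thit)\ge\delta>0$ along a subsequence. Expanding in eigenfunctions, write $\eta=Z\phi+\eta^\perp$. Here $Z$ is standard normal and independent of $\eta^\perp$, and $\phi$ is an eigenfunction for $\lambda_1$ with $\sum_x\pi(x)\phi_x^2=1/(\lambda_1\thit)\ge\delta$. We have $\phi_x^2\le G(x,x)\le1$, and $\phi$ has mean zero. Hence $\pi(\phi\ge\delta/4)\ge\delta/4$.

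Since $x^*(\eta)$ has law $\pi$, it follows that $\max(\eta+\phi)\ge M+\delta/4$ with probability at least $\delta/4$. But the law of $\eta+\phi$ has density $e^{Z-1/2}$ with respect to the law of $\eta$. So $\max(\eta+\phi)-\sqrt{2\Lambda}\to0$ in probability as well, a contradiction.
\end{proof}

\subsection{The planar lattice}\label{sec-plane}
We indicate how the known planar upper bounds follow. On $\mathbb Z_N^2$ with unit conductances, $G(x,y)=\frac1{2\pi}\log\frac N{1+d(x,y)}+O(1)$. Hence $\thit=\frac m\pi\log N+O(m)$ and $\gamma=O(1/\log N)$. By \eqref{main-up},
$$\CC/m\le M^2+\tfrac1{2\pi}\log N\log\log N+O(\log N)\quad\text{in probability}.$$
Substituting \eqref{torusM} gives the upper half of \eqref{torusC}.

Next let $B$ be a box of side $N$ in $\mathbb Z^2$, with its exterior wired to a vertex $o$. Then $\sigma^2=\frac1{2\pi}\log N+O(1)$. By \cite[Theorem 1.4]{DZ14}, for fixed $z\ge0$ and large $N$, the field pinned at $o$ satisfies
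$$\P\big(\sqrt{2\pi}\,M>2\log N-\tfrac34\log\log N+z\big)\le K(1+z)e^{-2z}.$$
Theorem \ref{thm-root} and the expansion of $h_\sigma$ turn this into
$$\limsup_{N\to\infty}\P\big(\sqrt{4\pi T}>2\log N-\tfrac12\log\log N+z\big)\le K(1+z)e^{-2z}.$$
This is the lattice counterpart of the upper bound on excursion counts in \cite{BRZ}.

\subsection{From networks to surfaces}
\begin{proof}[Proof of Corollary \ref{cor-surf}]
Measure time in units of $|S|/\pi$. The Green function of $S$ is $-\frac1\pi\log d(x,y)+O(1)$. By optional stopping, the mean time to get from $x$ to within $\epsilon/2$ of $y$ is at most $\log(1+d(x,y)/\epsilon)+O(1)$.

The exponential map provides a Lipschitz surjection $p:[0,1]^2\to S$. Choose a power of two $N\asymp1/\epsilon$ so large that the points $p(i/N)$, $i\in\{1,\dots,N\}^2$, are $\epsilon/3$-dense. Let $\tau_i$ be the hitting time of the closed ball of radius $\epsilon/2$ about $p(i/N)$. Then $\CC_\epsilon\le\max_i\tau_i$. For some power of two $q\ge2$ depending only on $S$,
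\begin{equation}\label{tau}
\E\tau_j\le\log(qN),\qquad\E\big[(\tau_j-\tau_i)_+\mid\mathcal F_{\tau_i}\big]\le\log(q|i-j|_\infty)\quad(i\ne j).
\end{equation}

To each proper dyadic subsquare of $\{1,\dots,qN\}^2$ attach a centered normal variable of variance $\log2$. Take these independent of each other and of the Brownian motion. Let $\xi_i$ be the sum over the squares containing $qi$, and let $G$ be the covariance of $\xi$. With $s=\log(qN)$, we have $G_{jj}=s$ and $\log(q|i-j|_\infty)\le G_{jj}-G_{ij}\le s$. For this branching random walk, $\E\max_i\xi_i\le2s-\frac34\log s+O(1)$, see \cite{BZ}, and $\Var(\max_i\xi_i)\le s$.

List the $n=N^2$ indices by increasing $\tau_i$, breaking ties by a fixed order, and define $M_k$ and $D_k$ from $\xi$ along this list. Let $y_1$ maximize $\xi$, and let $y_{l+1}$ maximize $\xi$ among the indices listed after $y_l$. This sequence ends at the last index of the list, say $y_\beta$. Given $\xi$, the event $\{y_l=i,\,y_{l+1}=j\}$ belongs to $\mathcal F_{\tau_i}$. So \eqref{tau} gives
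\begin{align*}
\E\max_i\tau_i&\le\E\Big[G_{y_1y_1}+\sum_{l<\beta}(G_{y_{l+1}y_{l+1}}-G_{y_ly_{l+1}})\Big]\\
&=\E\Big[\sum_{l<\beta}(G_{y_ly_l}-G_{y_ly_{l+1}})+G_{y_\beta y_\beta}\Big].
\end{align*}
Now condition on the Brownian motion instead. The indices $y_l$ with $l<\beta$ occupy exactly the positions $k$ with $D_k>0$. By Gaussian integration by parts, the last expression equals
$$\E\Big[\sum_kM_kD_k+M_n^2\Big]=\frac12\,\E\Big[M_1^2+\sum_kD_k^2+M_n^2\Big].$$
Applying \eqref{gap2} to $\xi/\sqrt s$ bounds this by
$$\tfrac12\big(4s^2-3s\log s+s\log s\big)+O(s)=2\big(s-\tfrac14\log s\big)^2+O(s).$$
Since $s=\log\epsilon^{-1}+O(1)$, the corollary follows.
\end{proof}

\end{document}
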